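\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dn}{D_\emptyset}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\VSTAT}{\mathrm{VSTAT}}
\newcommand{\SDA}{\mathrm{SDA}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Statistical Query Algorithms and Low-Degree Threshold Tests\\ Simulate Each Other}
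\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brennan, Bresler, Hopkins, Li and Schramm showed that the standard lower-bound criteria for statistical query (SQ) algorithms and for low-degree polynomials nearly coincide. We prove an equivalence between the algorithms themselves, where a low-degree algorithm may threshold an arbitrary sum of functions of few samples. Suppose every alternative has density within $1\pm1/\poly(k)$ of the null, as happens for any problem with bounded likelihood ratios after dilution by null samples. Then $2^k$ queries to $\VSTAT(m)$ can be simulated by a threshold test of degree $O(k)$ on $O(km)$ samples. Conversely, every threshold test of degree $k$ on $m$ samples can be simulated by $(2mk)^{O(k)}$ queries to $\VSTAT(O(m^2))$. The square and the exponent $O(k)$ are both necessary. For fixed degree we prove a polynomial equivalence with no dilution. As corollaries we obtain lower bounds against polynomial threshold functions for planted XOR, parity and bipartite planted clique. The main tool is a restriction lemma for polynomials whose error is polynomial in the degree.
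\end{abstract}

\section{Introduction}

Much of the evidence for information-computation gaps consists of lower bounds in restricted models of computation. Statistical query (SQ) algorithms and low-degree polynomials are two of the most widely used models, and they usually predict the same thresholds. Brennan, Bresler, Hopkins, Li and Schramm \cite{BBHLS} explained this agreement by relating the two quantities from which the lower bounds are derived: the statistical dimension, and the norm of the low-degree likelihood ratio.

Neither quantity is an algorithm. A small statistical dimension need not yield an SQ algorithm, and a polynomial with a large mean under the alternative need not yield a test with small error. Moreover, a bound on the \emph{mean} of every low-degree polynomial does not obviously control the \emph{sign} of such a polynomial. Ruling out thresholded polynomials is a recognized open direction \cite{Wein,DKLP,HKKLMT}, where progress has been confined to particular models or particular polynomials. This leaves the following question.
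\begin{quote}
\emph{Can a successful SQ algorithm be turned into a successful low-degree test, and can every successful low-degree test be turned into an SQ algorithm?}
\end{quote}
We give a positive answer for large classes of testing problems. Both simulations preserve the probability of success up to a small additive error.

\subsection{Hypothesis Testing and Models of Computation}

\paragraph{Hypothesis Testing.}
A testing problem $\calS$ consists of a null distribution $\Dn$ on a space $\Omega$, alternatives $D_u$, and a prior $\mu$ on $u$. Under $H_0$ the samples are i.i.d.\ from $\Dn$. Under $H_1$ we draw $u\sim\mu$ once, and the samples are i.i.d.\ from $D_u$. The \emph{advantage} of a $\{0,1\}$-valued test is $\Pr_{H_1}[\text{output }1]-\Pr_{H_0}[\text{output }1]$. We write $\overline D_u=dD_u/d\Dn$ and $\ip{f,g}=\E_{\Dn}fg$, and set
\[
h_u=\overline D_u-1,\qquad X=\ip{h_u,h_v}\quad\text{for independent }u,v\sim\mu .
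\]

\paragraph{Low-Degree Tests.}
We use the notion of degree from \cite{BBHLS}, which counts how many samples interact.

\begin{definition}[Threshold test]
A function $P:\Omega^m\to\R$ has \emph{samplewise degree $k$} if $P(x)=\sum_{|S|\le k}P_S(x_S)$ for some measurable functions $P_S$. It has samplewise degree $(d,k)$ if, in addition, each $P_S$ is a polynomial of degree at most $d$ in each sample. The associated \emph{threshold test} is $\one[P>0]$.
\end{definition}

Every polynomial threshold function (PTF) of total degree $k$ is a threshold test of samplewise degree $(k,k)$. By contrast, $P$ is called a \emph{good distinguisher} if $|\E_{H_1}P-\E_{H_0}P|>\sqrt{\Var_{H_0}P}$.

\paragraph{Statistical Queries and Statistical Dimension.}
Given a query $\phi:\Omega\to[0,1]$ with mean $p$, the oracle $\VSTAT(m)$ returns any number within $\max(1/m,\sqrt{p(1-p)/m})$ of $p$ \cite{Kearns,FGRVX}. Algorithms may be adaptive and randomized, and their advantage is measured against the worst legal oracle. The statistical dimension $\SDA(m)$ is the largest integer $q$ such that $\E[\,|X|\mid A]\le1/m$ for all events $A$ of probability at least $q^{-2}$.

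For $\Omega\subseteq\R^n$, let $f^{\le d}$ be the projection of $f$ onto polynomials of degree at most $d$, and let $f^{>d}=f-f^{\le d}$. A problem is \emph{$(\delta,k)$-nice} if $\|\E_u(h_u^{>k})^{\otimes k}\|\le\delta$. The result we strengthen is the following.

\begin{theorem}[Main theorem of \cite{BBHLS}]\label{thm:old}
Let $k$ be even and let the problem be $(m^{-k/2}/4,k)$-nice.
\begin{enumerate}
\item If $\SDA(m')\le(2m/m')^{k/2}$ for some $m'\le m$ (in particular, if $o(2^{k/2})$ queries to $\VSTAT(m/3)$ suffice), then there is a good $4mk$-sample distinguisher of degree at most $k^2$.
\item If there is a good $m$-sample distinguisher of degree $k$, then $\SDA(m')\le(2m/m')^{O(k)}$ for some $m'\le m$.
\end{enumerate}
\end{theorem}

\subsection{Our Results}

Some hypothesis on the problem is unavoidable, since a test on three samples can succeed while every efficient SQ algorithm fails (Appendix~\ref{app:tight}). Our hypotheses limit the information in one sample.

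\begin{definition}[Bounded, weak and diluted problems]
A problem is \emph{$B$-bounded} if $\overline D_u\le B$ for all $u$, and \emph{$\beta$-weak} if $|h_u|\le\beta$ for all $u$. Its \emph{$\eta$-dilution} $\calS_\eta$ has alternatives $(1-\eta)\Dn+\eta D_u$.
\end{definition}

Dilution multiplies $h_u$ by $\eta$. So it turns a $B$-bounded problem into an $\eta B$-weak one, and it rescales $m$ in $\SDA(m)$ by exactly $\eta^{-2}$. It plays the role here that noise plays for niceness in \cite{BBHLS}.

\paragraph{Main Theorem.}
Throughout, $c>0$ is a small absolute constant. The case to keep in mind is $\eps$ constant and $k$ polylogarithmic in $m$.

\begin{theorem}[Main Theorem, see Sections~\ref{sec:sq-to-test} and~\ref{sec:test-to-sq}]\label{thm:main}
Let $k\ge1$, $\eps\in(0,1/2)$ and $\theta=c\eps^6/k^8$, and let the problem be $(\theta/2)$-weak.
\begin{enumerate}
\item Suppose an algorithm making $q\le\eps2^k$ queries to $\VSTAT(m)$ has advantage $a$. Then a threshold test of samplewise degree $2k$ on $O(km/\eps)$ samples has advantage at least $a-2\eps$. If $k$ is even and the problem is also $((32m)^{-k/2},k)$-nice, then a PTF of total degree at most $2k^2$ on as many samples has advantage at least $a-3\eps$.
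\item Suppose a threshold test of samplewise degree $k$ on $m$ samples has advantage $a>\eps$, and let $M=\lceil2m/\theta\rceil$. Then:
\begin{enumerate}
\item an algorithm making $\lceil(4M)^{2k}\ln(1/\eps)\rceil$ queries to $\VSTAT(144m^2)$ has advantage at least $a-\eps$;
\item there is a good $M$-sample distinguisher of samplewise degree $2k$, and $\SDA(M')\le(16M/M')^{2k}$ for some $M'\le8M$.
\end{enumerate}
\end{enumerate}
\end{theorem}

Part 1 produces a test with two-sided error, where Theorem~\ref{thm:old} produces a distinguisher. Part 2 starts from an arbitrary threshold test, with no control on its moments, and produces an actual SQ algorithm. Part 2(b) shows that on weak problems the usual lower-bound calculations also rule out all threshold tests, with only a $\poly(k)$ loss in the number of samples.

For a $B$-bounded problem $\calS$, take $\eta=\theta/(2B)$. The algorithm that part 2(a) builds for $\calS_\eta$ also solves $\calS$, since it looks for shifts in query means and these are larger in $\calS$. Conversely, Theorem~\ref{thm:sq-to-test} turns an SQ algorithm for $\calS$ into a test for $\calS_\eta$. Thus SQ algorithms correspond to the threshold tests that tolerate dilution. When the degree is fixed, dilution can be dropped.

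\begin{theorem}[No dilution, see Section~\ref{sec:bounded}]\label{thm:bounded}
Let the problem be $B$-bounded and let $\eps\in(0,1/2)$. If a threshold test of samplewise degree $k$ on $m$ samples has advantage $a>\eps$, then an algorithm making $N$ queries to $\VSTAT(N)$ has advantage at least $a-\eps$, where $N=(mB/\eps)^{2^{O(k^2)}}$.
\end{theorem}

Combine this with Theorem~\ref{thm:sq-to-test}, which assumes nothing about the problem. For $\poly(n)$-bounded problems, and up to an additive $1/\poly(n)$ in the advantage, \emph{$\poly(n)$ queries to $\VSTAT(\poly(n))$ have exactly the power of threshold tests of constant samplewise degree on $\poly(n)$ samples}.

Finally, boundedness can be dropped if the test has low degree within each sample.

\begin{theorem}[Arbitrary alternatives, see Section~\ref{sec:arbitrary}]\label{thm:arbitrary}
Let $\Dn$ be standard Gaussian or uniform on $\{\pm1\}^n$. Let $\eps\in(0,1/2)$ and $\eta\le\theta=c\eps^6k^{-8}3^{-16d}$. If $\calS_\eta$ has an $m$-sample threshold test of samplewise degree $(d,k)$ with advantage at least $\eps$, then $\calS_\eta$ has a good $\lceil m/\theta\rceil$-sample distinguisher of samplewise degree $(2d,2k)$.
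\end{theorem}

\begin{remark}[Necessary Losses]
Appendix~\ref{app:tight} shows that in part 2(a) the exponent $2$ in $\VSTAT(O(m^2))$ cannot be lowered, and that $m^{\Omega(k)}$ queries are needed. It also shows that Theorem~\ref{thm:bounded} must depend polynomially on $B$.
\end{remark}

\begin{remark}[Scope]
Niceness does not imply weakness, so Theorem~\ref{thm:old} covers problems that Theorem~\ref{thm:main} reaches only after dilution. We do not know whether dilution can be avoided at polylogarithmic degree. We have not optimized the exponents in $\theta$. As usual in both models, queries and tests need not be efficiently computable.
\end{remark}

\subsubsection{Overview of Techniques}

\paragraph{Proof Sketch of Theorem~\ref{thm:main}.}
Part 1 is elementary, so we describe part 2. Draw two null samples for each position and use a sign $z_i$ to select one of them. Uniform signs produce $H_0$. For a weak problem we can produce $H_1$ from the same pairs, by biasing only the signs in a random set $R$ of density $\theta$. Given the pairs, the test is a PTF of degree $k$ in $z$.

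We show that fixing the signs outside $R$ usually leaves a polynomial whose fluctuations are tiny compared with its mean. Its sign can then change only if its squared fluctuation, a polynomial of degree $2k$, has a large expectation under the biased signs. This forces a large low-degree likelihood ratio. Hence $\ip{h_u,h_v}$ is often large, and the functions $h_v$ are useful queries.

\paragraph{The Restriction Lemma.}
The difficulty is to allow $\theta=1/\poly(k)$. The recent proof of the Gotsman--Linial conjecture \cite{OpenAI} shows that the \emph{sign} of a degree-$k$ polynomial is stable under such noise. We need control in $L^2$, and the direct conversion by hypercontractivity loses $2^{\Theta(k)}$. We avoid this loss in two steps. First we upgrade stability of signs to stability of \emph{values}, for vector-valued polynomials. Then we compare consecutive Fourier levels from the top down, so that anticoncentration is only ever applied to sums of independent terms.

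\paragraph{Avoiding Dilution.}
For Theorem~\ref{thm:bounded} we replace samples one at a time. The threshold seen by one sample can be imitated by comparing it with an independent null sample. In that comparison the terms not involving the sample cancel, which lowers the degree by one.

\subsubsection{Applications: Lower Bounds for Threshold Tests}

Our theorems turn short moment calculations into lower bounds for threshold tests. Section~\ref{sec:examples} treats planted XOR, parity, and the bipartite planted clique problem of \cite{FGRVX}. The last of these is already diluted, so it needs no modification.

\begin{corollary}[see Section~\ref{sec:clique}]\label{cor:clique}
Fix $\alpha,\eps\in(0,1/2)$. For large $N$, no PTF of degree at most $\frac{\alpha}{26}\log_2N$ has advantage $\eps$ for bipartite planted clique with $N$ rows, $N$ columns and clique size $N^{1/2-\alpha}$.
\end{corollary}

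\subsection{Prior Work}

The closest work is \cite{BBHLS}. Later comparisons connect the low-degree criterion \cite{FP} and the statistical dimension \cite{CMZZ} with Franz--Parisi criteria. These also relate criteria rather than algorithms.

\paragraph{Threshold Tests.}
Diakonikolas, Kane, Liu and Pittas \cite{DKLP} proved PTF lower bounds for non-Gaussian component analysis and asked about other problems, including planted clique. Their bound was refined in \cite{Wan}. Yu \cite{Yu} treats symmetric PTFs for random lifts. Hsieh et al.\ \cite{HKKLMT} show that a small low-degree likelihood ratio, together with constant noise, defeats symmetric polynomials of vectors and constant-size subgraph counts. We need heavier noise but allow every polynomial. The bibliography of \cite{Wan} also lists a work titled \emph{PTF lower bounds from low-degree testing lower bounds in additive noise models}. We have not seen it, and we claim no priority for such models. We know of no earlier general simulation of threshold tests by SQ algorithms.

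\paragraph{Restriction Lemmas.}
Kabanets, Kane and Lu \cite{KKL} proved a restriction lemma for Boolean polynomials. It has a better dependence on $\theta$ than ours, but loses logarithmic factors raised to the power $O(k^2)$. In Gaussian space, polynomial dependence on $k$ is known \cite{Kane,OST,KM}, and our comparison of consecutive levels is modeled on Kane's comparison of consecutive derivatives. Passing from average sensitivity to noise sensitivity through random blocks is standard; see \cite{DRST}.

\paragraph{Statistical Queries.}
Lemmas~\ref{lem:transcript} and~\ref{lem:cover} are standard arguments \cite{FGRVX,Feldman}. Part 1 of Theorem~\ref{thm:main} is related to the simulation in \cite[Appendix B]{BBHLS}, which controls only the mean under $H_1$. Queries on $k$ samples were reduced to ordinary queries in \cite{BKW,FG}, the latter under a boundedness assumption like ours. A threshold test is a nonlinear function of all $m$ samples, so those reductions do not apply to it.

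\paragraph{Organization.}
Section~\ref{sec:prelims} collects preliminaries. Section~\ref{sec:sq-to-test} proves part 1 of Theorem~\ref{thm:main}. Section~\ref{sec:restriction} proves the restriction lemma, and Section~\ref{sec:test-to-sq} deduces part 2. Section~\ref{sec:beyond} proves Theorems~\ref{thm:bounded} and~\ref{thm:arbitrary}, and Section~\ref{sec:examples} contains the applications.

\section{Preliminaries}\label{sec:prelims}

We assume $\sup_u\|h_u\|_2<\infty$. Note that $\ip{h_u,\phi}=\E_{D_u}\phi-\E_{\Dn}\phi$. Let $X_d=\ip{h_u^{\le d},h_v^{\le d}}$ and $X_\infty=X$, and let samplewise degree $(\infty,k)$ mean samplewise degree $k$.

\begin{fact}[{\cite[Sections 2 and 3]{BBHLS}}]\label{fact:ldlr}
The maximum of $|\E_{H_1}P-\E_{H_0}P|^2/\Var_{H_0}P$ over $M$-sample functions of samplewise degree $(d,k)$ equals $\sum_{t=1}^k\binom Mt\E X_d^t$. Each $\E X_d^t=\|\E_u(h_u^{\le d})^{\otimes t}\|^2$ is nonnegative.
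\end{fact}

We will also use that $\binom Mt\ge(M/m)^t\binom mt$ for $M\ge m$.

\paragraph{Queries and Covers.}
A query $\phi$ \emph{detects $u$ at level $m$} if $\E_{\Dn}\phi$ is not a legal answer of $\VSTAT(m)$ for $D_u$.

\begin{lemma}\label{lem:transcript}
If $q$ queries to $\VSTAT(m)$ achieve advantage $a$, then there are fixed queries $\phi_1,\dots,\phi_q$ which together detect a set of measure at least $a$. If $\phi$ detects $u$, and $\Delta=|\ip{h_u,\phi}|$, $p=\E_{\Dn}\phi$ and $s^2=p(1-p)$, then
\[
\Delta>1/m\qquad\text{and}\qquad \Var_{\Dn}\phi\le s^2\le2m\Delta^2 .
\]
\end{lemma}
\begin{proof}
Let the oracle answer $\E_{\Dn}\phi$ whenever this is legal. Fix the algorithm's coins, and let $\phi_1,\dots,\phi_q$ be its queries under $H_0$. If none detects $u$, then the run on $D_u$ is the same as the run on $\Dn$. Averaging over the coins gives the first claim. For the second, let $p_u=\E_{D_u}\phi$. Detection means $\Delta>1/m$ and $p_u(1-p_u)<m\Delta^2$. Hence $s^2\le p_u(1-p_u)+\Delta\le2m\Delta^2$.
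\end{proof}

\begin{lemma}\label{lem:cover}
Let a test have advantage $a>\eps$, and let $\Delta,\rho\in(0,1/2]$. Suppose that whenever the test has advantage at least $\eps$ under a conditional prior $\mu'=\mu(\cdot\mid U)$, some query satisfies $\Pr_{u\sim\mu'}[|\ip{h_u,\phi}|>\Delta]\ge\rho$. Then $\lceil\rho^{-1}\ln(1/\eps)\rceil$ queries to $\VSTAT(\Delta^{-2})$ achieve advantage at least $a-\eps$.
\end{lemma}
\begin{proof}
Say that $\phi$ covers $u$ if $|\ip{h_u,\phi}|>\Delta$. Choose queries one at a time, and let $U$ be the uncovered set. While $\mu(U^c)<a-\eps$, the set $U$ contributes more than $\eps$ to the advantage of the test. So $\mu(U)>\eps$, the conditional advantage exceeds $\eps$, and a new query covers a $\rho$ fraction of $U$. The process therefore stops within the stated number of steps. The algorithm asks all these queries, and outputs $1$ if some answer is more than $\Delta/2$ from its null mean. The oracle's error is at most $\Delta/2$, so the output is $0$ under $H_0$ and $1$ for every covered $u$.
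\end{proof}

\paragraph{Average Sensitivity.}
Write $z^{\oplus i}$ for $z\in\{\pm1\}^L$ with coordinate $i$ flipped. The next theorem is the only deep result we import; Remark~\ref{rem:alternative} gives a substitute.

\begin{theorem}[\cite{OpenAI}]\label{thm:gl}
If $F:\{\pm1\}^L\to\R$ has degree at most $d$ and $f=\one[F>0]$, then $\sum_{i=1}^L\Pr_z[f(z)\ne f(z^{\oplus i})]\le8d\sqrt L$ for uniform $z$.
\end{theorem}

\section{Statistical Query Algorithms Imply Threshold Tests}\label{sec:sq-to-test}

Part 1 of Theorem~\ref{thm:main} is the case $\eta=1$, $d=k$, $q\le\eps2^k$ of the following theorem.

\begin{theorem}\label{thm:sq-to-test}
Suppose $q$ queries to $\VSTAT(m)$ achieve advantage $a$ on $\calS$. Let $k\ge1$, $\eps,\eta\in(0,1]$, and
$b=\lceil128m\eta^{-2}\max(1/\eps,(q/\eps)^{2/k})\rceil$.
Then $\calS_\eta$ has a threshold test of samplewise degree $2k$ on $kb$ samples with advantage at least $a-2\eps$.

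If moreover $\calS$ is $2$-bounded, $k$ is even, and $\|\E_u(h_u^{>d})^{\otimes k}\|\le(\eps/q)(8m)^{-k/2}$, then a PTF of total degree at most $2kd$ on $kb$ samples has advantage at least $a-3\eps$.
\end{theorem}
\begin{proof}
Take the queries from Lemma~\ref{lem:transcript}. Discard those with $s=0$, which detect nothing, and put $g_j=(\phi_j-p_j)/s_j$. Under the null, $g_j$ has mean $0$ and variance at most $1$. Suppose $\phi_j$ detects $u$, and let $\omega$ and $\sigma^2$ be the mean and variance of $g_j$ under the diluted $D_u$. Then $|\omega|=\eta\Delta/s_j\ge\eta/\sqrt{2m}$ and $\sigma^2\le(s_j^2+\Delta)/s_j^2\le3m\Delta^2/s_j^2$. In particular
\begin{equation}\label{eq:snr}
\omega^2\ge\frac{\eta^2}{8m},\qquad\sigma^2\le\frac{16m}{\eta^2}\,\omega^2 .
\end{equation}
Split the samples into $k$ batches of size $b$. Let $Z_{j\ell}$ be $b^{-1/2}$ times the sum of $g_j$ over batch $\ell$, and set
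\[
P=\sum_j\prod_{\ell=1}^k(1+Z_{j\ell}^2)-\frac{2^kq}{\eps}.
\]
This has samplewise degree $2k$. Under $H_0$ each product has mean at most $2^k$, so $\Pr_{H_0}[P>0]\le\eps$.

Now fix $u$ and $j$ satisfying \eqref{eq:snr}. By Chebyshev's inequality, $|Z_{j\ell}|<\sqrt b\,|\omega|/2$ with probability at most $64m/(\eta^2b)\le\eps/2$. By Markov's inequality, with probability at least $1-\eps$, at least $k/2$ batches have $Z_{j\ell}^2\ge b\omega^2/4\ge4(q/\eps)^{2/k}$. In that case $P>0$. The advantage is therefore at least $a(1-\eps)-\eps$.

For the second statement, replace $g_j$ by $g_j^{\le d}$. We have
\[
\E_u\ip{h_u,g_j^{>d}}^k=\ip{\E_u(h_u^{>d})^{\otimes k},g_j^{\otimes k}}\le(\eps/q)(8m)^{-k/2}.
\]
So outside a set of $u$ of measure $\eps$, all $j$ satisfy $|\ip{h_u,g_j^{>d}}|\le(8m)^{-1/2}$. If $\phi_j$ detects such a $u$, then $g_j^{\le d}$ has $|\omega|\ge\eta/\sqrt{8m}$, and $\sigma^2\le2$ by boundedness. Thus \eqref{eq:snr} still holds, and the same argument applies.
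\end{proof}

\section{A Restriction Lemma for Polynomials}\label{sec:restriction}

Fix a probability space $(\Omega,\pi)$ and a finite-dimensional space $V$ of mean-zero functions on which $\|\cdot\|_2$ is a norm. Suppose $\|f\|_4\le\kappa\|f\|_2$ for all $f\in V$, where $\kappa\ge1$. A \emph{polynomial of degree $k$ over $V$} is a function $P=\sum_{S\subseteq[m],|S|\le k}P_S$ with $P_S\in V^{\otimes S}$; the summands are orthogonal. We need two cases:
\begin{itemize}
\item $\Omega=\{\pm1\}$ with the uniform measure, where $\kappa=1$;
\item $V$ consists of the mean-zero polynomials of degree at most $d$ in standard Gaussians or uniform signs, where $\kappa=3^{d/2}$ by hypercontractivity \cite{OD}.
\end{itemize}

A \emph{$\theta$-random set} contains each index independently with probability $\theta$. Choose a $\theta$-random $R\subseteq[m]$, and fix the variables outside $R$ to independent draws from $\pi$. This restricts $P$ to a polynomial $f=\sum_{S\subseteq R}f_S$. Let $W_j=\sum_{|S|=j}\|f_S\|_2^2$.

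\begin{theorem}[Restriction Lemma]\label{thm:restriction}
For $0<\delta\le2^{-12}\kappa^{-4}$,
\[
\Pr[\,W_{j+1}>\delta W_j\text{ for some }j\ge0\,]\le10^6\,\kappa^6k^2\,\theta^{1/4}\delta^{-1/2}.
\]
\end{theorem}

The proof rests on the following lemma, which says that values are stable under noise.

\begin{lemma}\label{lem:stable}
Let $Q$ be a function of samplewise degree $k$ on $\Omega^n$ with values in a finite-dimensional Hilbert space. Let $x\sim\pi^{\otimes n}$, and obtain $x'$ by resampling a $\theta$-random set of coordinates. For $\lambda\in(0,1]$,
\[
\Pr\big[\|Q(x)-Q(x')\|^2>\lambda(\|Q(x)\|^2+\|Q(x')\|^2)\big]\le41\,k\,\theta^{1/4}\lambda^{-1/2}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:restriction}]
For $0\le j<k$, let $\calE_j$ be the event that $W_{j+1}>\delta W_j$ and $W_{l+1}\le\delta W_l$ for all $l>j$. Since $W_{k+1}=0$, it suffices to bound each $\Pr[\calE_j]$. On $\calE_j$,
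\begin{equation}\label{eq:levels}
W_{j+1}>0,\qquad W_j<W_{j+1}/\delta,\qquad\sum_{l\ge j+2}W_l\le2\delta W_{j+1}.
\end{equation}

\emph{Splitting $R$.}
Put each element of $R$ into a set $T$ independently with probability $1/(j+1)$, and let $A=R\setminus T$. Given $A$, the set $T$ is a $\theta'$-random subset of $A^c$ with $\theta'\le\theta$. For $x\in\Omega^{A^c}$, let $Q(x)$ be the level-$j$ part of the polynomial in the variables $A$ that remains after substituting $x$ into $P$. Then $Q$ takes values in $\bigoplus_{S\subseteq A,|S|=j}V^{\otimes S}$, has samplewise degree $k$, and depends only on $P$, $j$ and $A$. Extend the restriction to a point $x\in\Omega^{A^c}$ by drawing $x_T$ from $\pi$, and let $x'$ resample $x_T$. Set
\[
p=\frac1{16\kappa^4},\qquad\lambda=\frac{p\delta}{512},
\]
and let $\mathcal U$ be the event in Lemma~\ref{lem:stable}. Applying that lemma conditionally on $A$ gives $\Pr[\mathcal U]\le41k\theta^{1/4}\lambda^{-1/2}$. We will show that $\Pr[\mathcal U\mid\calE_j]\ge p/14$. Dividing, and summing over $j$, then proves the theorem.

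\emph{The linear part.}
Fix $R$ and $x_{R^c}$ in $\calE_j$. As a function of $x_T$, write $Q=Q_0+Q_1+Q_{\ge2}$ according to level. The three parts collect the terms $f_S$ with $|S\cap A|=j$ and with $|S\cap T|$ equal to $0$, equal to $1$, and at least $2$. Therefore
\[
\|Q_0\|^2\le W_j,\qquad H:=\E\|Q_1\|^2=\sum_{|S|=j+1,\ |S\cap T|=1}\|f_S\|_2^2,\qquad\E\|Q_{\ge2}\|^2\le2\delta W_{j+1}.
\]
A set of size $j+1$ meets $T$ exactly once with probability $(1-\frac1{j+1})^j\ge1/e$. So $\E_TH\ge W_{j+1}/e$, while $H\le W_{j+1}$ always. Hence $H\ge W_{j+1}/4$ with probability at least $1/7$. Fix such a $T$.

We have $Q_1=\sum_{i\in T}q_i(x_i)$, where each coordinate of $q_i$ lies in $V$. Minkowski's inequality gives $\E\|q_i\|^4\le\kappa^4(\E\|q_i\|^2)^2$. The vectors $\xi_i=q_i(x_i)-q_i(x_i')$ are independent and centered, with $\E\|\xi_i\|^4\le4\kappa^4(\E\|\xi_i\|^2)^2$. So $Y=\|\sum_i\xi_i\|^2$ satisfies $\E Y=2H$ and
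\[
\E Y^2\le\sum_i\E\|\xi_i\|^4+3\sum_{i\ne i'}\E\|\xi_i\|^2\,\E\|\xi_{i'}\|^2\le4\kappa^4(2H)^2 .
\]
By the Paley--Zygmund inequality, $Y\ge H$ with probability at least $p$.

\emph{The other parts.}
We have $\E\|Q_{\ge2}(x)-Q_{\ge2}(x')\|^2\le16\delta H$, so this squared norm exceeds $H/4$ with probability at most $64\delta\le p/4$. By \eqref{eq:levels}, $\E(\|Q(x)\|^2+\|Q(x')\|^2)\le16H/\delta$, so this sum exceeds $64H/(p\delta)$ with probability at most $p/4$. Thus with probability at least $p/2$,
\[
\|Q(x)-Q(x')\|^2\ge H/4>H/8\ge\lambda(\|Q(x)\|^2+\|Q(x')\|^2).
\]
This gives $\Pr[\mathcal U\mid\calE_j]\ge p/14$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
We may assume the claimed bound is less than $1$. Let $L=\lfloor1/\theta\rfloor\ge1/(2\theta)$ and $\ell=\lceil L^{1/4}\lambda^{-1/2}\rceil$. The assumption gives $\ell\le L/2$.

Independently assign each coordinate to at most one of $L$ blocks, each block having probability $\theta$. Draw $x^+,x^-\sim\pi^{\otimes n}$. For $z\in\{\pm1\}^L$, let $x^z$ agree with $x^{z_i}$ on block $i$ and with $x^+$ outside the blocks. For uniform $z$ and $i$, the pair $(x^z,x^{z^{\oplus i}})$ has the law of $(x,x')$. Condition on the blocks and on $x^\pm$. Then $G(z)=Q(x^z)$ has degree at most $k$ in $z$. Let $\partial_iG(z)=(G(z)-G(z^{\oplus i}))/2$.

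Choose distinct $i_1,\dots,i_\ell\in[L]$ uniformly at random, put $I_r=\{i_1,\dots,i_r\}$, and define
\[
F_r(z)=\E_{z_{I_r}}\Big[\|\partial_{i_1}G(z)\|^2-\tfrac\lambda2\|G(z)\|^2\Big].
\]
Each $F_r$ is a real polynomial of degree at most $2k$. The event to be bounded is $F_1(z)>0$.

Since $F_{r+1}(z)$ is the average of $F_r(z)$ and $F_r(z^{\oplus i_{r+1}})$,
\[
\Pr[F_r>0]\le\Pr[F_{r+1}>0]+\Pr[F_r(z)>0\ge F_r(z^{\oplus i_{r+1}})].
\]
Given $i_1,\dots,i_r$, the index $i_{r+1}$ is uniform among at least $L/2$ coordinates. By Theorem~\ref{thm:gl}, the last probability is at most $16k/\sqrt L$.

To bound $\Pr[F_\ell>0]$, condition on the set $I_\ell$ and on $z$ outside it. The restriction of $G$ to this subcube has degree at most $k$, so Parseval's identity gives $\sum_{i\in I_\ell}\E\|\partial_iG\|^2\le k\E\|G\|^2$. At most $2k/\lambda$ indices $i$ can have $\E\|\partial_iG\|^2>\frac\lambda2\E\|G\|^2$, and $i_1$ is uniform in $I_\ell$. Altogether,
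\[
\Pr[F_1>0]\le\frac{16k\ell}{\sqrt L}+\frac{2k}{\lambda\ell}\le34\,kL^{-1/4}\lambda^{-1/2}\le41\,k\,\theta^{1/4}\lambda^{-1/2}.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:alternative}
Theorem~\ref{thm:gl} can be replaced by a bound with a short linear-algebraic proof \cite{Gre}: a ratio $f$ of degree-$d$ polynomials with nonvanishing denominator satisfies $\sum_i\E(f(z)-f(z^{\oplus i}))^2=O(d\sqrt L)\|f\|_\infty^2$. Apply it to
\[
\rho_r=\frac{\E_{z_{I_r}}\|\partial_{i_1}G\|^2}{\zeta+\E_{z_{I_r}}\|G\|^2}\in[0,1],\qquad\zeta>0 .
\]
Since $\rho_{r+1}(z)$ lies between $\rho_r(z)$ and $\rho_r(z^{\oplus i_{r+1}})$, we get $\|\rho_r-\rho_{r+1}\|_2=O(\sqrt kL^{-1/4})$. Also $\E\rho_\ell^2\le\E\rho_\ell\le k/\ell$. Taking $\ell=\lceil L^{1/6}\rceil$ and $\zeta\to0$ proves Lemma~\ref{lem:stable} with the bound $O(k\theta^{1/6}\lambda^{-2})$. Our theorems then follow with larger absolute exponents in $\theta$.
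\end{remark}

We will use the restriction lemma in the following form.

\begin{proposition}\label{prop:fool}
Let $P$ have degree $k$ over $V$, let $\eps\in(0,1)$, and let $\theta=c\eps^6k^{-8}\kappa^{-32}$. For each $R\subseteq[m]$ let $\nu_R$ be a distribution on $\Omega^R$. Suppose that
\[
\Big|\E_{\nu_R}g^2-\E_{\pi^{\otimes R}}g^2\Big|\le\Lambda_R\|g^2\|_2
\]
for every polynomial $g$ of degree $k$ over $V$ in the variables $R$. Let $x\sim\pi^{\otimes m}$. Draw $y$ by choosing a $\theta$-random $R$, and then $y_R\sim\nu_R$ and $y_{R^c}\sim\pi^{\otimes R^c}$ independently. Then
\[
\big|\Pr[P(y)>0]-\Pr[P(x)>0]\big|\le\frac\eps2+\frac\eps8\Big(1+\E_R\Lambda_R\Big).
\]
\end{proposition}
\begin{proof}
We first record Bonami's inequality in this setting:
\begin{equation}\label{eq:bonami}
\|g\|_4^2\le\sum_S(4\kappa^2)^{|S|}\|g_S\|_2^2 .
\end{equation}
For $s\in\R$ and $v\in V$, the bound $4|sv^3|\le2s^2v^2+2v^4$ gives $\E(s+v)^4\le(s^2+4\kappa^2\|v\|_2^2)^2$. Write $g=g_0+\sum_\alpha g_\alpha e_\alpha(x_m)$ for an orthonormal basis $(e_\alpha)$ of $V$. Minkowski's inequality then gives $\|g\|_4^2\le\|g_0\|_4^2+4\kappa^2\sum_\alpha\|g_\alpha\|_4^2$, and \eqref{eq:bonami} follows by induction on the number of variables.

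Couple $x$ and $y$ to agree outside $R$, and let $f$ be the resulting restriction of $P$. Take $\delta=2^{-12}\eps\kappa^{-4}$. For $c$ small, Theorem~\ref{thm:restriction} shows that $W_j\le\delta^jW_0$ for all $j$, except with probability $\eps/2$. Suppose this holds. If $W_0=0$, then $f$ vanishes and the two outputs agree. Otherwise let $g=f/f_\emptyset-1$. By \eqref{eq:bonami},
\[
\|g\|_2^2\le\|g^2\|_2=\|g\|_4^2\le\sum_{j\ge1}(4\kappa^2\delta)^j\le\eps/8 .
\]
The sign of $f$ equals that of $f_\emptyset$ unless $g^2\ge1$. This exception has probability at most $\eps/8$ under $\pi^{\otimes R}$, and at most $(1+\Lambda_R)\eps/8$ under $\nu_R$. So the two conditional probabilities of $f>0$ differ by at most $(1+\Lambda_R)\eps/8$. Now average over the restriction.
\end{proof}

In particular, a $2k$-wise uniform distribution on the cube fools PTFs of degree $k$, once all but a random $1/\poly(k)$ fraction of its bits are resampled.

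\section{Threshold Tests Imply Statistical Query Algorithms}\label{sec:test-to-sq}

In this section $\theta=c\eps^6/k^8$ and $M=\lceil2m/\theta\rceil\le3m/\theta$. Part 2 of Theorem~\ref{thm:main} is a consequence of the following moment bound.

\begin{theorem}\label{thm:moment}
Suppose a $(\theta/2)$-weak problem has an $m$-sample threshold test of samplewise degree $k$ with advantage at least $\eps$. Then $\sum_{t=1}^{2k}\binom Mt\E X^t>1$, and consequently $\|X\|_{2k}>1/(2M)$.
\end{theorem}
\begin{proof}
Let the test be $\one[P>0]$. Draw $2m$ independent null samples $w_i^+,w_i^-$, and for $z\in\{\pm1\}^m$ put $P_w(z)=P(w_1^{z_1},\dots,w_m^{z_m})$. For every $w$ this is a polynomial of degree at most $k$ in $z$. If $z$ is uniform, the selected samples follow $H_0$.

To generate $H_1$, draw $u\sim\mu$ and a $\theta$-random set $R$. Choose the signs independently, with mean $0$ for $i\notin R$ and with mean
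\[
b_{u,i}=\frac{h_u(w_i^+)-h_u(w_i^-)}{\theta}\in[-1,1]
\]
for $i\in R$. Averaged over $R$, the sign $z_i$ has mean $h_u(w_i^+)-h_u(w_i^-)$. Since $\E_{\Dn}h_u=0$, the selected sample has relative density
\[
x\mapsto2\E_{w\sim\Dn}\frac{1+h_u(x)-h_u(w)}{2}=1+h_u(x).
\]
Given $u$, the positions are independent. So the selected samples follow $H_1$ exactly.

Now condition on $w$, and let $\nu_R$ be the law of $z_R$ given $R$, averaged over $u$. If $g$ has degree $k$ then $g^2$ has degree $2k$. By Cauchy--Schwarz in the Fourier basis, Proposition~\ref{prop:fool} applies to $P_w$ with $\kappa=1$ and
\[
\Lambda_{R,w}^2=\sum_{S\subseteq R,\ 1\le|S|\le2k}\Big(\E_u\prod_{i\in S}b_{u,i}\Big)^2 .
\]
Averaging its conclusion over $w$ gives $\eps\le\eps/2+(\eps/8)(1+\E\Lambda_{R,w})$, so $\E\Lambda_{R,w}\ge3$. On the other hand, $\E_w[b_{u,i}b_{v,i}]=2\ip{h_u,h_v}/\theta^2$ and $\Pr[S\subseteq R]=\theta^{|S|}$. Hence
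\[
9\le\E\Lambda_{R,w}^2=\sum_{t=1}^{2k}\binom mt\Big(\frac2\theta\Big)^t\E X^t\le\sum_{t=1}^{2k}\binom Mt\E X^t .
\]
If $\|X\|_{2k}\le1/(2M)$, the last sum would be at most $\sum_{t\ge1}2^{-t}=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 2]
For (a) we check the hypothesis of Lemma~\ref{lem:cover}. Conditioning the prior preserves weakness. So Theorem~\ref{thm:moment} applies to any conditional prior $\mu'$ under which the test has advantage at least $\eps$. As $|X|\le1$,
\[
\Pr_{u,v\sim\mu'}\big[|X|>1/(4M)\big]\ge(2M)^{-2k}-(4M)^{-2k}\ge(4M)^{-2k}.
\]
Fix a $v$ for which the same bound holds over $u$ alone, and use the query $\phi=\frac12+h_v/\theta\in[0,1]$. When $|X|>1/(4M)$, we have $|\ip{h_u,\phi}|>1/(4M\theta)\ge1/(12m)$. Apply Lemma~\ref{lem:cover} with $\Delta=1/(12m)$ and $\rho=(4M)^{-2k}$.

For (b), the distinguisher comes from Theorem~\ref{thm:moment} and Fact~\ref{fact:ldlr}. Next, some integer $r\ge0$ satisfies $\Pr[|X|>2^r/(8M)]\ge4^{-2k(r+1)}$. Otherwise
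\[
\E X^{2k}\le(8M)^{-2k}\Big(1+\sum_{r\ge0}4^{-k(r+1)}\Big)<(2M)^{-2k}.
\]
For $M'=8M/2^r$, this event shows that $\SDA(M')<4^{k(r+1)}=(16M/M')^{2k}$.
\end{proof}

\section{Extensions Beyond Weak Problems}\label{sec:beyond}

\subsection{Bounded Problems Without Dilution}\label{sec:bounded}

Let $\tau=\sup_\phi\E_u|\ip{h_u,\phi}|\le1$, where $\phi$ ranges over queries.

\begin{proposition}\label{prop:bounded}
On a $B$-bounded problem, every $m$-sample threshold test of samplewise degree $k$ has advantage at most $(2^{k+1}Bm)^3\,\tau^{4^{-k^2}}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Let $\tau_0=(\eps/(2^{k+1}Bm)^3)^{4^{k^2}}$. Under any prior for which the test has advantage at least $\eps$, Proposition~\ref{prop:bounded} gives $\tau\ge\tau_0$. Some query then has $\E_u|\ip{h_u,\phi}|>\tau_0/2$, so $\Pr_u[|\ip{h_u,\phi}|>\tau_0/4]\ge\tau_0/4$. Apply Lemma~\ref{lem:cover} with $\Delta=\rho=\tau_0/4$.
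\end{proof}

To prove the proposition, we replace fixed thresholds by random ones.

\begin{claim}\label{claim:quantile}
Let $g:\Omega\to\R$, let $J\subseteq\R$ be an upper half-line, and let $\rho\in(0,1/2]$. Draw $w\sim\Dn$, and draw $\succ$ uniformly from $\{>,\ge\}$. With probability at least $\rho/2$, the symmetric difference of $\{g\in J\}$ and $\{g\succ g(w)\}$ has $\Dn$-measure at most $\rho$.
\end{claim}
\begin{proof}
Let $\nu$ be the law of $g$ under $\Dn$. Suppose $\nu(J)\ge\rho$, and let $t=\inf\{s:\nu(J\cap(-\infty,s])\ge\rho\}$, possibly $+\infty$. With probability at least $\rho$ we have $g(w)\in J$ and $g(w)\le t$. Then $\{g\ge g(w)\}$ is contained in $\{g\in J\}$, and omits measure at most $\nu(J\cap(-\infty,t))\le\rho$. Otherwise $\nu(J^c)\ge\rho$, and the symmetric argument applies to the top of $J^c$ with the relation $>$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
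An \emph{$(r,l)$-event} is an intersection of $r$ subsets of $\Omega^m$, each of the form $\{P>0\}$ or $\{P\ge0\}$ with $P$ of samplewise degree $l$. For $I\subseteq[m]$, let $D_u^I$ be the product measure equal to $D_u$ on $I$ and to $\Dn$ elsewhere. Define
\[
e(r,l)=\sup_{\calE,I}\ \E_u\big|D_u^I(\calE)-\Dn^{\otimes m}(\calE)\big|,
\]
where $\calE$ ranges over $(r,l)$-events. Then $e(r,0)=0$, and the advantage is at most $e(1,k)$. We claim that
\begin{equation}\label{eq:recursion}
e(r,l)\le4rBm\,\big(\tau+B^2e(2r,l-1)\big)^{1/(r+2)} .
\end{equation}

Fix $\calE$, defined by $P_1,\dots,P_r$. Add the elements of $I$ one at a time, and consider the step that adds $i$ to a set $I'$. Write $y$ for sample $i$ and $x$ for the other samples. Let $\calE_x=\{y:(x,y)\in\calE\}$ and $\Delta_u(x)=|\ip{h_u,\one_{\calE_x}}|\le1$. The step changes the probability of $\calE$ by at most $\E_{x\sim D_u^{I'}}\Delta_u(x)$.

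Let $g_s(x,y)$ be the sum of the terms of $P_s$ that involve sample $i$. For fixed $y$ it has samplewise degree $l-1$ in $x$. Also $\calE_x=\bigcap_s\{y:g_s(x,y)\in J_s\}$ for upper half-lines $J_s$ depending on $x$. Draw independent pairs $(w_s,\succ_s)$ as in Claim~\ref{claim:quantile}, and put
\[
O_x=\bigcap_{s=1}^r\{y:g_s(x,y)\succ_sg_s(x,w_s)\},\qquad\Psi_u(x)=\E_{w,\succ}\ip{h_u,\one_{O_x}}^2 .
\]
Apply the claim with $\rho=\Delta_u(x)/(2rB)$. Since $|h_u|\le B$, we have $|\ip{h_u,\one_{O_x}}|\ge\Delta_u(x)/2$ with probability at least $(\rho/2)^r$. Therefore
\begin{equation}\label{eq:psi}
\Psi_u(x)\ge\big(\Delta_u(x)/(4rB)\big)^{r+2}.
\end{equation}

When $x$ is drawn from the null, $O_x$ is independent of $u$, so $\E_u\E_x\Psi_u(x)\le\tau$. To pass to $D_u^{I'}$, expand the square:
\[
\Psi_u(x)=\E_{w,\succ}\ \E_{y,y'\sim\Dn}h_u(y)h_u(y')\,\one[y,y'\in O_x].
\]
For fixed $w,\succ,y,y'$, the set $\{x:y,y'\in O_x\}$ is a $(2r,l-1)$-event that does not depend on $u$. Hence $\E_u\E_{x\sim D_u^{I'}}\Psi_u(x)\le\tau+B^2e(2r,l-1)$. Combining this with \eqref{eq:psi} and Jensen's inequality, and summing over at most $m$ steps, gives \eqref{eq:recursion}.

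Finally, put $C=2^{k+1}Bm$ and $e_j=e(2^j,k-j)$. For $j<k$, \eqref{eq:recursion} gives $e_j\le C\,(C^2\max(\tau,e_{j+1}))^{1/(2^j+2)}$. By downward induction from $e_k=0$, we get $e_j\le C^3\tau^{\gamma_j}$, where $\gamma_j=\prod_{i=j}^{k-1}(2^i+2)^{-1}$. It remains to note that $\gamma_0\ge2^{-k(k+3)/2}\ge4^{-k^2}$.
\end{proof}

\subsection{Arbitrary Alternatives}\label{sec:arbitrary}

\begin{proof}[Proof of Theorem~\ref{thm:arbitrary}]
Let $\pi=\Dn$ and let $V$ be the mean-zero polynomials of degree at most $d$, so that $\kappa^{32}=3^{16d}$. The test thresholds a polynomial of degree $k$ over $V$. Let $\nu_R$ be the law of $|R|$ samples under the alternative of $\calS_{\eta/\theta}$. Then the vector $y$ in Proposition~\ref{prop:fool} follows the alternative of $\calS_\eta$.

Let $X_{2d}$ refer to the problem $\calS_\eta$; the corresponding variable for $\calS_{\eta/\theta}$ is $X_{2d}/\theta^2$. Since $g^2$ has samplewise degree $(2d,2k)$, Fact~\ref{fact:ldlr} lets us take $\Lambda_R^2=\sum_{t=1}^{2k}\binom{|R|}t\theta^{-2t}\E X_{2d}^t$. As before, advantage $\eps$ forces $\E\Lambda_R\ge3$. With $M=\lceil m/\theta\rceil$,
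\[
9\le\E\Lambda_R^2=\sum_{t=1}^{2k}\binom mt\theta^{-t}\E X_{2d}^t\le\sum_{t=1}^{2k}\binom Mt\E X_{2d}^t .
\]
Fact~\ref{fact:ldlr} now provides the distinguisher.
\end{proof}

\section{Example Applications}\label{sec:examples}

\subsection{Planted XOR and Parity}

Let $\theta=c\eps^6/k^8$. By Theorem~\ref{thm:moment}, a $(\theta/2)$-weak problem with $\|X\|_{2k}\le\theta/(6m)$ has no $m$-sample threshold test of samplewise degree $k$ and advantage $\eps$.

In \emph{planted $r$-XOR with bias $\beta$}, a null sample is a uniform $(i_1,\dots,i_r,s)\in[n]^r\times\{\pm1\}$. The alternatives have $h_u=\beta s\,u_{i_1}\cdots u_{i_r}$, for uniform $u\in\{\pm1\}^n$. In \emph{parity with bias $\beta$}, a null sample is a uniform $(a,s)\in\mathbb F_2^n\times\{\pm1\}$. The alternatives have $h_u=\beta s(-1)^{a\cdot u}$, for uniform $u\in\mathbb F_2^n$.

\begin{corollary}
Let $\beta\le\theta/2$. A threshold test of samplewise degree $k$ with advantage $\eps$ needs more than $\frac\theta{6\beta^2}(\frac n{2rk})^{r/2}$ samples for planted $r$-XOR, and more than $\frac\theta{6\beta^2}2^{n/(2k)}$ samples for parity. For noiseless parity ($\beta=1$), constant advantage with $\poly(n)$ samples requires $k=\Omega(\sqrt{\log n})$.
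\end{corollary}
\begin{proof}
For XOR, $X=\beta^2(u\cdot v/n)^r$, and Khintchine's inequality gives $\|X\|_{2k}\le\beta^2(2rk/n)^{r/2}$. For parity, $X=\beta^2\one[u=v]$, so $\|X\|_{2k}=\beta^22^{-n/(2k)}$. Noiseless parity is $2$-bounded and has $\tau\le2^{-n/2}$ by Bessel's inequality, so the last claim follows from Proposition~\ref{prop:bounded}.
\end{proof}

\paragraph{Comparison with prior work.}
For fixed $r$ and polylogarithmic $k$ and $1/\beta$, the XOR bound is $n^{r/2}$ up to polylogarithmic factors. This matches known polynomial-time algorithms \cite{FPV}.

\subsection{Bipartite Planted Clique}\label{sec:clique}

We use the formulation in \cite{BBHLS} of the problem from \cite{FGRVX}. A null sample is a uniform row in $\{0,1\}^N$, and there are $m=N$ rows. The hidden set $u\subseteq[N]$ contains each column independently with probability $K/N$. Under $D_u$, with probability $\eta=K/N$, the entries of the row in $u$ are set to $1$.

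\begin{proof}[Proof of Corollary~\ref{cor:clique}]
Let $K=N^{1/2-\alpha}$ and $d=k=\lfloor\frac\alpha{26}\log_2N\rfloor$. Since $16\log_23<26$, the parameter $\theta$ in Theorem~\ref{thm:arbitrary} satisfies $\theta\ge N^{-\alpha}\ge\eta$ for large $N$. The problem is an $\eta$-dilution, and $X=\eta^2(2^{|u\cap v|}-1)$ with $|u\cap v|\sim\mathrm{Bin}(N,K^2/N^2)$. For $t\le2k$ and large $N$,
\[
\E X^t\le\eta^{2t}\big(\E2^{t|u\cap v|}-1\big)\le\eta^{2t}\big(\exp(2^tN^{-2\alpha})-1\big)\le\eta^{2t}.
\]
With $M=\lceil N/\theta\rceil$ we have $M\eta^2\le2N^{-\alpha}$, so $\sum_{t=1}^{2k}\binom Mt\E X^t<1$. By Fact~\ref{fact:ldlr} there is no good $M$-sample distinguisher of samplewise degree $2k$. Theorem~\ref{thm:arbitrary} therefore rules out the test.
\end{proof}

\appendix
\section{Counterexamples to Stronger Simulations}\label{app:tight}

The examples below are standard. In each, the null and the prior are uniform, and we consider algorithms making $q$ queries to $\VSTAT(m')$ with advantage at least $1/2$. By Lemma~\ref{lem:transcript}, some query detects a set of measure at least $1/(2q)$. In the first two examples, $k$ and $\beta$ are constants with $\beta$ small, and $N\to\infty$.

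\paragraph{The square is necessary.}
We use Paninski's construction \cite{Pan}. Let $\Omega=[N]\times\{\pm1\}$ and $h_u(i,s)=\beta su_i$, for $u\in\{\pm1\}^N$. The statistic $\sum_{a<b}\one[i_a=i_b]s_as_b$ has samplewise degree $2$. Its mean is $0$ under $H_0$ and $\binom m2\beta^2/N$ under $H_1$. Its variance is at most $m^2/N+m^3\beta^2/N^2$ under both. So a threshold test has advantage $0.99$ with $m=O(\sqrt N)$ samples.

For any query, $\ip{h_u,\phi}$ is a Rademacher sum with variance at most $\beta^2\Var(\phi)/N$. By Lemma~\ref{lem:transcript} and Hoeffding's inequality, $\phi$ detects a set of measure at most $2\exp(-N/(4\beta^2m'))$. Hence $m'=\Omega(m^2/\ln(4q))$.

\paragraph{The number of queries is necessary.}
Let $\Omega=\{\pm1\}^N$ and $h_u(x)=\beta x_u$, for $u\in[N]$. The $N$ coordinate queries to $\VSTAT(O(1))$ solve this problem. By Theorem~\ref{thm:sq-to-test}, a threshold test of samplewise degree $2k$ has advantage $0.99$ with $m=O(N^{2/k})$ samples. Bessel's inequality gives $\sum_u\ip{h_u,\phi}^2\le\beta^2\Var(\phi)$, so a query detects at most $2\beta^2m'$ alternatives. For $m'=O(m^2)$ this forces $q=\Omega(m^{k/2-2})$.

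\paragraph{Boundedness is necessary.}
This is a version of the hyperplane example in \cite{FG}. Let $p$ be prime, let $\Omega=\mathbb F_p^2$, and let $D_u$ be uniform on a line $u$. The problem is $p$-bounded. Testing whether three samples are collinear has advantage at least $1-2/p$.

The Gram matrix $\ip{h_u,h_v}=|u\cap v|-1$ has one block $pI-J$ for each class of parallel lines, where $J$ is the all-ones matrix. Its norm is $p$, so $\sum_u\ip{h_u,\phi}^2\le p$ for every query. A query therefore detects at most $p(m')^2$ of the $p(p+1)$ lines, and $q\,(m')^2\ge p/2$.

\end{document}
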